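\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\La}{\Lambda}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
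\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Homeomorphism classification of 4-manifolds]{Homeomorphism classification of 4-manifolds whose fundamental group is finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the cancellation problem for closed oriented topological 4-manifolds with finite fundamental group and positive second Betti number. Within a stable homeomorphism class, these manifolds are classified by the integral intersection form, together with a finite level structure, and by one further invariant. The latter lies in a finite abelian group built from $K_1$ of the $p$-adic group rings, and all its values occur. If the fundamental group has periodic cohomology, we deduce that two such manifolds are homeomorphic if and only if they are stably homeomorphic and have isometric intersection forms.
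\end{abstract}

\maketitle

\section*{Introduction}

Two 4-manifolds are called \emph{stably homeomorphic} if they become homeomorphic after connected sum with copies of $S^2\times S^2$. Here, and throughout, 4-manifolds are closed, connected, oriented and topological, and homeomorphisms preserve the orientation.

Freedman classified the simply connected 4-manifolds (see \cite{FQ}), and Hambleton and Kreck \cite{HK88} began the extension to finite fundamental groups. Up to homotopy equivalence, the quadratic 2-type is a complete invariant when the Sylow 2-subgroup is cyclic or quaternion \cite{HK88,Bau}, abelian on two generators \cite{KPR}, or dihedral \cite{KNR}.

The homeomorphism classification has two steps. Kreck \cite{Kr} reduced the stable classification to bordism. What remains is the \emph{cancellation problem}, which asks for the manifolds with a given stable class and Euler characteristic. For finite fundamental groups, Hambleton and Kreck proved that the manifold is unique if it has an $S^2\times S^2$ summand, and they settled the case of cyclic groups \cite[Theorems B and C]{HK93}. Without such a summand, uniqueness can fail even for indefinite intersection forms. This was shown by Kreck and Schafer \cite{KS} for doubles of 2-complexes, and Hambleton and Nicholson \cite{HN} found arbitrarily large families of doubles using their quadratic bias invariant. In general there is an obstruction in Kreck's monoid $l_5(\Z\pi)$, which Crowley and Sixt \cite{CS} described by an exact sequence of sets.

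In this article we give a complete invariant for arbitrary finite fundamental groups and determine its values. It is a 4-manifold counterpart of Browning's invariant for 2-complexes \cite{Br}.

Fix a 4-manifold $M$ with finite fundamental group $\pi$, its normal 1-type $\xi\colon B\to BSTop$, and a normal 1-smoothing $M\to B$. By a \emph{normal bordism} we mean a $\xi$-bordism $W$ from $M$ to a normal 1-smoothing $M'$ with $\chi(M')=\chi(M)$, taken up to $\xi$-bordism relative to the boundary. The manifolds $M'$ which occur are exactly those with the stable class and Euler characteristic of $M$ \cite{Kr}.

Let $Q_M$ be $H_2(M;\Z)$ modulo torsion, with its intersection form. Let $L_M$ be the kernel of $w_2\colon\pi_2(M)\to\Z/2$, with its equivariant intersection form $\lambda$. Its image $\ol L_M\subseteq Q_M$ is an even lattice of finite index, whose discriminant form we denote by $D_M=\ol L_M^{\#}/\ol L_M$. A normal bordism gives a stable homeomorphism, and hence an isomorphism $\partial_W\colon D_M\to D_{M'}$. An isometry $h\colon Q_M\to Q_{M'}$ is \emph{compatible} with $W$ if it maps $\ol L_M$ onto $\ol L_{M'}$ and induces $\partial_W$.

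\begin{thmx}\label{thm:A}
Let $M$ be a $4$-manifold with finite fundamental group. Suppose that $b_2(M)>0$ or that $H_1(M;\Z)$ has odd order. Then there is a finite abelian group $\cB^+(M)$, which is the same for all $M'$ as above, and an invariant $\beta(W,h)\in\cB^+(M)$ of compatible pairs, additive under composition, with the following properties.
\begin{enumerate}[\normalfont(i)]
\item We have $\beta(W,h)=0$ if and only if $W$ is represented by an $s$-cobordism inducing $h$. Thus an isometry $h$ is induced by a homeomorphism if and only if $\beta(W,h)=0$ for some compatible $W$.
\item Every element of $\cB^+(M)$ is of the form $\beta(W,h)$.
\item Every even lattice with the rank and signature of $Q_M$, together with an isomorphism from $D_M$ to its discriminant form, is isomorphic to $(\ol L_{M'},\partial_W)$ for some $W$.
\end{enumerate}
\end{thmx}

For indefinite forms the lattice can be absorbed into the abelian invariant. Let $\cS(M)$ be the set of normal 1-smoothings $M'$ as above, up to homeomorphism over $\xi$. Homeomorphism types are the orbits in $\cS(M)$ of those automorphisms of $\xi$ which fix the bordism class of $M$.

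\begin{thmx}\label{thm:B}
Let $M$ be a $4$-manifold with finite fundamental group such that $Q_M$ is indefinite of rank at least three. Then there is a finite abelian group $\cB(M)$ and an additive invariant $\beta(W)\in\cB(M)$ which vanishes if and only if $W$ is represented by an $s$-cobordism. It induces a bijection
\[\cS(M)\xrightarrow{\ \cong\ }\coker\bigl(\beta\colon\Omega_5(\xi)\to\cB(M)\bigr).\]
\end{thmx}

Both groups are read off from the completions of $\lambda$ at the primes dividing $|\pi|$. Consider the invertible matrices $\Psi$ of even size over $\Z_p\pi$ for which $\Psi+\Psi^*$ is the Gram matrix of a tuple $x$ in $L_M\otimes\Z_p$. Their classes form a subgroup $T_p\subseteq K_1(\Z_p\pi)$. Those for which the isometry $v\mapsto v-\lambda(v,x)\Psi^{-1}x$ acts trivially on $\ol L_M\otimes\Z_p$ form a subgroup $T_p^+$. There is an exact sequence
\begin{equation}\label{eq:intro}\tag{$*$}
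0\to\coker\Bigl(\pi\to\bigoplus_{p\mid|\pi|}K_1(\Z_p\pi)/\Z_p^\times T_p^+\Bigr)\to\cB^+(M)\to(\Z/2)^s\to0,
\end{equation}
where $s$ counts the non-trivial finite simple orthogonal $\Z\pi$-modules for which the self-intersection form of $L_M$ vanishes. The group $\cB(M)$ has a similar description in terms of $T_p$; see Theorem~\ref{thm:local} and Definition~\ref{def:B}.

The group $\cB^+(M)$ is often zero. This leads to the following extension of the Hambleton--Kreck classification for cyclic groups, which includes definite forms.

\begin{thmx}\label{thm:C}
Let $M$ and $M'$ be stably homeomorphic $4$-manifolds with finite fundamental group $\pi$. Suppose that $\pi$ has periodic cohomology and $b_2(M)\ge1$, or that $\pi$ has a balanced presentation and $b_2(M)\ge3$. Then every isometry $Q_M\to Q_{M'}$ is induced by a homeomorphism.
\end{thmx}

Each $M'$ is obtained from some $M\#r(S^2\times S^2)$ by removing a hyperbolic summand, and we call a basis of such a summand a frame. The proofs of Theorems~\ref{thm:A} and~\ref{thm:B} come down to three tasks:
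\begin{enumerate}
\item Translate normal bordisms modulo $s$-cobordisms into equivalence classes of frames.
\item Classify frames over $\Z_p\pi$.
\item Prove a local-global principle for frames.
\end{enumerate}
These are carried out in Sections~\ref{sec:top}, \ref{sec:local} and~\ref{sec:global}, following the definitions in Section~\ref{sec:prelim}. Section~\ref{sec:vanish} contains the proof of Theorem~\ref{thm:C} and two examples. We use transvections as in \cite{Bass,HK93}, and strong approximation as in the work of Eichler and Kneser on quadratic forms. No $S^2\times S^2$ summand is needed, because $\lambda$ is automatically indefinite at each non-trivial real representation of $\pi$.

For a finite subgroup of $\SO(3)$, the class of groups considered in \cite{KNR}, Proposition~\ref{prop:vanish} gives $\cB^+(M)=0$ once $b_2(M)\ge5$. Every compatible isometry is then induced by a homeomorphism.

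We end with two limitations. We do not compute $\beta$ on $\Omega_5(\xi)$ for general $\pi$. Also, Theorem~\ref{thm:A} omits the rational homology spheres with a connected double cover. For these the stabiliser in Lemma~\ref{lem:trans} has torus factors, and so does not have strong approximation.

\section{Preliminaries}\label{sec:prelim}

We begin by defining frames and their equivalence. Let $\pi$ be a finite group, $\La=\Z\pi$ and $\La_p=\Z_p\pi$. In this section $R=R_0\pi$, where $R_0$ is $\Z$ or $\Z_p$. We write $\varepsilon\colon R\to R_0$ for the augmentation, and $a^*$ for the involution induced by $g\mapsto g^{-1}$ and for the conjugate transpose of a matrix.

\begin{definition}[Forms]
A \emph{form} is a finitely generated, torsion free left $R$-module $V$ with a nondegenerate hermitian pairing $\lambda$ such that each $\lambda(v,v)$ can be written as $c+c^*$. We regard tuples $x,y$ of elements of $V$ as columns and put $\lambda(x,y)=(\lambda(x_i,y_j))$, so that $\lambda(ax,by)=a\lambda(x,y)b^*$. A \emph{Seifert matrix} for $x$ is a matrix $c$ with $c+c^*=\lambda(x,x)$.
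\end{definition}

Each tuple has a Seifert matrix, unique up to adding $a-a^*$. So a form has a unique quadratic refinement in the sense of Wall. We write $\ol V$ for $R_0\otimes_RV$ modulo torsion, with the pairing $\varepsilon\lambda$. This is a form for the trivial group, and we put $D(V)=\ol V^\#/\ol V$.

\begin{definition}[Frames]
A \emph{frame} of rank $r$ in $V$ is a pair $\phi=(E,F)$ of $r$-tuples with $\lambda(E,E)=\lambda(F,F)=0$ and $\lambda(E,F)=1$. Equivalently, it is an embedding of the hyperbolic form $H^r=H(R^r)$. Its orthogonal complement is denoted by $V_\phi$.

Two frames are \emph{adjacent} if they have the same $E$ or the same $F$. Their complements are then identified through $E^\perp/\langle E\rangle$ or $F^\perp/\langle F\rangle$. Frames joined by a chain of adjacent frames are \emph{equivalent}, and the composite isometry of complements is the \emph{transport} along the chain.
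\end{definition}

For an $r$-tuple $x$ in $V_\phi$ with Seifert matrix $c$, define the \emph{transvection}
\begin{equation}\label{eq:t}
t^+(x,c)\colon\ aE+bF+v\longmapsto\bigl(a-bc-\lambda(v,x)\bigr)E+bF+(v+bx),\qquad v\in V_\phi.
\end{equation}
Define $t^-(x,c)$ by exchanging $E$ and $F$. These are isometries of $V$, and we let $\cE(\phi)$ be the group which they generate. The frames adjacent to $\phi$ are exactly the $t^\pm(x,c)\phi$. Hence the frames equivalent to $\phi$ are the $g\phi$ with $g\in\cE(\phi)$, and the transports are the restrictions $g|_{V_\phi}$.

Transvections act trivially on $D(V)$. Each transvection of $\ol V$ based at $\ol\phi$ lifts to $V$: lift $x$, and correct a Seifert matrix of the lift by some $a-a^*$.

The isometry group $U_r(R)$ of $H^r$ acts on frames from the right. Let $\sigma\in U_1(R)$ exchange the two basis vectors. For $a\in GL_r(R)$, let $H(a)$ send $(E,F)$ to $(aE,(a^*)^{-1}F)$. In $U(R)=\bigcup_rU_r(R)$, the elements $t^\pm(0,c)$ generate the commutator subgroup $EU(R)$ \cite[Chapter II]{Bass}. This contains $u\oplus u^{-1}$ for all $u$, and $H(a)$ for elementary $a$. Put $KU_1(R)=U(R)/EU(R)$. The group $KU_1(\Z)$ is generated by $\sigma$ and $H(-1)$, because $L_1(\Z)=0$ \cite[Theorem 13A.1]{Wall}.

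To \emph{stabilise} a frame $\phi$ of $V$ is to replace it by the frame $\phi\oplus\psi$ of $V\perp H^n$, where $\psi$ is the standard frame of $H^n$.

\begin{lemma}\label{lem:sub}
Every element of $\cE(\psi)$ lies in $\cE(\phi\oplus\psi)$ after further stabilisation.
\end{lemma}

\begin{proof}
Write $x=x_0+aE+bF$ with $x_0$ in $V_\phi$. The transvection $t^+(x,c)$ based at $\psi$ is the product of some $t^+(x_0,c_0)$ with $t^+(aE,0)$ and $t^+(bF,0)$. The first two are transvections based at $\phi\oplus\psi$, and the third is $H$ of an elementary matrix. The case of $t^-$ is symmetric.
\end{proof}

\begin{definition}[Markings]
Let $L$ be a form and let $\phi_0$ be the standard frame of $V=L\perp H^r$. Let $\cF(L)$ be the set of rank $r$ frames of $V$, for all $r$, modulo equivalence and stabilisation. A \emph{marking} of such a frame $\phi$ is an isometry $h\colon\ol L\to\ol V_\phi$ which induces the identification $D(L)=D(V)=D(V_\phi)$. Markings are carried along chains by transport, and $\cF^+(L)$ denotes the resulting set of stable classes of marked frames. A frame is \emph{special} if $\ol\phi=\ol\phi_0$. Special frames are always marked by the identity.
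\end{definition}

The group $KU_1(R)$ acts on $\cF(L)$ and $\cF^+(L)$. Indeed, right multiplication by $t^\pm(0,c)$ gives an adjacent frame, with trivial transport. So $EU(R)$ fixes every class, and $\phi u$ is stably equivalent to $\phi\oplus\psi u$. The class of the latter depends only on that of $\phi$.

\begin{lemma}\label{lem:refl}
Let $\Psi$ be an invertible Seifert matrix for an $n$-tuple $x$ in $V$. Put
\[s_{x,\Psi}(v)=v-\lambda(v,x)\Psi^{-1}x,\qquad w_\Psi\colon(E,F)\mapsto(-(\Psi^*)^{-1}F,-\Psi E).\]
Then the isometry $s_{x,\Psi}\oplus w_\Psi$ of $V\perp H^n$ lies in $\cE(\psi)$. In $KU_1(R)$ we have $w_\Psi=\sigma^nH(-\Psi)$.
\end{lemma}

\begin{proof}
Let $\psi=(E,F)$, $F'=F+x-\Psi E$ and $E'=-(\Psi^*)^{-1}F$. The frames $(E,F)$, $(E,F')$, $(E',F')$, $(E',-\Psi E)$ form a chain. Along it, $v$ is sent successively to $v-\lambda(v,x)E$, to $s_{x,\Psi}(v)-\lambda(v,x)\Psi^{-1}F$, and to $s_{x,\Psi}(v)$. The last statement follows from the definitions.
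\end{proof}

\begin{lemma}\label{lem:special}
Every element of $\cF^+(L)/KU_1(R_0)$ is represented by a special frame.
\end{lemma}

\begin{proof}
Given $(\phi,h)$, let $f$ be the isometry of $\ol V$ which extends $h^{-1}$ and sends $\ol\phi$ to $\ol\phi_0$. It acts trivially on $D(V)$. So, for a basis $x$ of $\ol V$, we can write $f(v)=v-\lambda(v,x)Ax$ with $A$ a matrix over $R_0$. As $f$ is an isometry, $A+A^*=\lambda(Ax,Ax)$. Let $c$ be a Seifert matrix for $x$ and consider the composite
\[t^+(-fx,c)\circ t^-(Ax,A^*)\circ t^+(x,c)\]
of transvections of $\ol V\perp H^n$ based at $\psi=(E,F)$. It sends $v\in\ol V$ successively to $v-\lambda(v,x)E$, to $fv-\lambda(v,x)E$, and to $fv$. Hence it equals $f\oplus u$ with $u\in U_n(R_0)$. Lift it to $g\in\cE(\psi)$. By Lemma~\ref{lem:sub}, $(\phi,h)$ is stably equivalent to $g(\phi\oplus\psi)$ with the identity marking. This frame becomes special on multiplication by $1\oplus u^{-1}$.
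\end{proof}

\section{Frames and normal bordisms}\label{sec:top}

We now relate frames to 4-manifolds. Let $N\to B$ be a normal 1-smoothing with finite fundamental group. Then $L_N$ is the kernel of $\pi_2(N)\to\pi_2(B)$, and it is a form by Wall's self-intersection formula. The fibre of $\xi$ has no homotopy above degree one, so $\xi$-structures extend uniquely over cells of dimension at least three.

Finite groups are good in the sense of \cite{FQ}. Hence $s$-cobordisms are products, and each frame $\phi=(E,F)$ of $L_N$ is the standard frame of a decomposition $N=N_\phi\#r(S^2\times S^2)$ \cite[Corollary 1.4]{PRT}. Choose such a decomposition, and let $Y_\phi$ be the trace of the surgeries on $E$. For frames of equal rank we obtain a normal bordism
\[W(\phi,\phi')=-Y_\phi\cup_NY_{\phi'}\]
from $N_\phi$ to $N_{\phi'}$. Stabilising the frames adds summands $S^2\times S^3$, which does not change the bordism class. The manifold $Y_{\phi'}\times I$ shows that
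\begin{equation}\label{eq:stack}
W(\phi,\phi')\cup W(\phi',\phi'')=W(\phi,\phi'')
\end{equation}
as bordism classes.

A \emph{move} on a frame is either the passage to an adjacent frame, or multiplication of one coordinate by $\sigma$ or by $H(\pm g)$ with $g\in\pi$. Moves of the second kind have trivial transport.

\begin{thm}\label{thm:top}
The bordism $W(\phi,\phi')$ is represented by an $s$-cobordism inducing a given isometry $f\colon L_{N_\phi}\to L_{N_{\phi'}}$ if and only if, after stabilisation, there is a sequence of moves from $\phi$ to $\phi'$ with transport $f$.
\end{thm}

The main step is a version of the variation formula from the theory of open books; compare \cite{Qu}.

\begin{lemma}\label{lem:torus}
Let $\Phi$ be a homeomorphism of $N$ whose mapping torus is null-bordant for some $\xi$-structure extending that of $N$. Then $\Phi_*^{-1}=s_{x,\Psi}$, where $x$ is a tuple in $L_N$ and $\Psi$ is an invertible Seifert matrix for $x$ with trivial Whitehead torsion.
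\end{lemma}

\begin{proof}
We use coefficients in $\La$, pulled back from $B$. This also fixes the lift of $\Phi$ which defines $\Phi_*$. Write the mapping torus as $N\times\R$ modulo $(y,t+1)\sim(\Phi y,t)$, with fibres $N_t$. Let $X$ be a null-bordism. By surgery below the middle dimension we may assume that $X\to B$ is 3-connected, so that each pair $(X,N_t)$ is 2-connected.

The boundary of $X$ is the union of product neighbourhoods of $N_0$ and $N_{1/2}$. By duality, $H_*(X,N_0)$ is concentrated in degree three, where it is stably free and stably based \cite[Chapter 2]{Wall}. After adding copies of $S^3\times S^3$ it has a preferred basis $a$. Then $x=\partial a$ is a tuple in $L_N$.

For $b\in H_3(X,N_0)$, let $b_t\in H_3(X,N_t)$ be obtained by sliding the boundary through time $t$. Sliding preserves preferred bases, and duality is simple. So the intersection matrix $\Psi=a_{1/2}\cdot a$ is invertible with trivial torsion.

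For $v\in H_2(N)$, the cylinder $v\times[-\frac12,\frac12]$, pushed into the interior of $X$, has intersection $\pm\lambda(v,x)$ with $a$. The sign is universal, and we choose the sign convention for intersections so that it is $+$. Since $a_{1/2}-a_{-1/2}$ is the cylinder on $x$, and $a_{-1/2}\cdot a=a\cdot a_{1/2}=-\Psi^*$, we get $\Psi+\Psi^*=\lambda(x,x)$.

Finally let $b=\Phi_*^{-1}v\times[0,1]\in H_3(X,N_0)$. Then $\partial b=v-\Phi_*^{-1}v$ and $b_{1/2}=v\times[-\frac12,\frac12]$. Hence $b=\lambda(v,x)\Psi^{-1}a$, and taking boundaries gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The bordism $W(\phi,\phi')$ has only 2- and 3-handles, with boundary matrix $\lambda(E',E)$. If this matrix is simple then the bordism is an $s$-cobordism, whichever decompositions were chosen. The induced isometry is
\[E^\perp/\langle E\rangle\cong E^\perp\cap E'^\perp\cong E'^\perp/\langle E'\rangle.\]
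Suppose that $\phi'$ is equal or adjacent to $\phi=(E,F)$, or is obtained from it using $H(\pm g)$. Then this observation applies to both $W(\phi,(F,E))$ and $W((F,E),\phi')$, and the composite isometry is the transport. For the move $\sigma$ we may use the same decomposition for both frames, and the bordism is then the connected sum of a product with copies of $S^2\times S^3$. By \eqref{eq:stack}, a sequence of moves therefore gives an $s$-cobordism inducing its transport.

Conversely, let $Z$ be an $s$-cobordism which represents $W(\phi,\phi')$ and induces $f$. It gives a homeomorphism $N_\phi\to N_{\phi'}$. After an isotopy this extends to $Y_\phi\to Y_{\phi'}$, restricting to a homeomorphism $\Phi$ of $N$ such that $\Phi_*\phi=\phi'$ and $\Phi_*$ extends $f$.

Cutting the null-bordant manifold $W(\phi,\phi')\cup-Z$ along $N$ leaves the double of $Y_\phi$ along $N_\phi$. The bordism $Y_\phi\times I$ replaces this double by $N\times I$. It consists of 3-handles, so the $\xi$-structure extends over it. Hence the mapping torus of $\Phi$ is null-bordant.

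By Lemmas~\ref{lem:torus}, \ref{lem:refl} and~\ref{lem:sub}, the isometry $\Phi_*^{-1}\oplus w_\Psi$ lies stably in $\cE(\phi'\oplus\psi)$. This gives a chain from $\phi'\oplus\psi$ to $\phi\oplus\psi w_\Psi$ with transport $f^{-1}$. As $\Psi$ has trivial torsion, $w_\Psi$ can be removed by moves with trivial transport.
\end{proof}

Every normal bordism $W$ from $M$ to $M'$ is of the form $W(\phi_0,\phi)$, where $N=M\#r(S^2\times S^2)$ and $N_\phi=M'$. This is the standard proof of Kreck's stable classification \cite[Theorem 2]{Kr}: one makes $W\to B$ 2-connected, trades handles until only 2- and 3-handles remain, and takes for $N$ the middle level.

We define $\partial_W$ as the identification $D_M=D_N=D_{M'}$. If $\phi'$ is a second choice of frame, then $W(\phi,\phi')$ is represented by $M'\times I$. By Theorem~\ref{thm:top}, the resulting identification of the complements of $\phi$ and $\phi'$ is a transport, so $\partial_W$ is well defined. It maps $Q_M/\ol L_M$ onto $Q_{M'}/\ol L_{M'}$. Hence the isometries compatible with $W$ are precisely the markings of $\phi$.

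\section{Computing frames over \texorpdfstring{$\Z_p\pi$}{the p-adic group ring}}\label{sec:local}

In this section $L$ is a form over $\La_p$, and we determine $\cF(L)$ and $\cF^+(L)$.

Let $J$ be the Jacobson radical of $\La_p$. For a simple right $\F_p\pi$-module $S$, let $k_S$ be its endomorphism field, $S^\vee$ its dual, and $L_S=S\otimes_{\La_p}L$. Then $\lambda$ induces a pairing $\lambda_S\colon L_S\times L_{S^\vee}\to k_S$. We call $S$ \emph{orthogonal} if it has a non-zero invariant symmetric $k_S$-bilinear form $\langle\,,\rangle$. In that case $\lambda_S$ is the polarisation of the \emph{self-intersection form} $q_S$, which is given by $q_S(y\otimes v)=\langle yc,y\rangle$ where $c+c^*=\lambda(v,v)$.

By Morita theory, the quadratic module $L/JL$ amounts to a collection of possibly degenerate spaces over finite fields \cite[Chapters I and II]{Kn}. Orthogonal modules give the quadratic forms $q_S$. The other self-dual modules give alternating or hermitian forms, and the remaining pairs $S,S^\vee$ give the pairings $\lambda_S$. We say that $L_S$ \emph{has a hyperbolic plane} if this holds for the corresponding space. This is so whenever $\lambda_S$ has rank at least three, or at least two if $S$ is not orthogonal.

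Isometries between nonsingular quadratic forms on projective modules lift from $\La_p/J$ to $\La_p$ \cite{Wall73}. In particular, hyperbolic planes and frames lift. Transvections lift as in Section~\ref{sec:prelim}.

Let $\Sigma$ be the set of orthogonal $S$ with $q_S=0$. Let $T\subseteq K_1(\La_p)$ be the set of classes of invertible Seifert matrices $\Psi$ of even size for tuples $x$ in $L$. Let $T^+$ be the set of classes of those for which $s_{x,\Psi}$ acts trivially on $\ol L$.

\begin{thm}\label{thm:local}
The group $KU_1(\La_p)$ acts transitively on $\cF(L)$ and $\cF^+(L)$, which thereby become abelian groups with zero $\phi_0$. The sets $T$ and $T^+$ are subgroups, and there are exact sequences
\begin{gather*}
0\to K_1(\La_p)/T\xrightarrow{H}\cF(L)\xrightarrow{\delta}(\Z/2)^{\Sigma}\to0,\\
0\to K_1(\La_p)/T^+\xrightarrow{H}\cF^+(L)\xrightarrow{\delta}(\Z/2)^{\Sigma\cup\{\F_p\}}\to0.
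\end{gather*}
\end{thm}

We will use the following observation twice. If $\phi=(E,F)$ and $\phi'=(E',F')$ are frames and $a=\lambda(E',F)$ is invertible, then
\begin{equation}\label{eq:chain}
\phi',\qquad(E',(a^*)^{-1}F),\qquad\phi H(a)
\end{equation}
is a chain.

\begin{lemma}\label{lem:witt}
Let $\phi'$ be a rank $r$ frame of $L\perp H^r$. Then $\phi'$ is equivalent to $\phi_1u$, where $\phi_1$ is adjacent to $\phi_0$ and $u\in U_r(\La_p)$. If $\ol\phi{}'$ lies in $\ol H{}^r$, then the transports involved can be taken to be the identity on $\ol L$.
\end{lemma}

\begin{proof}
Write $\phi_0=(E,F)$, $E'=aE+bF+x$ and $F'=a'E+b'F+x'$. Then
\[ab'^*+ba'^*+\lambda(x,x')=1.\]
The ring $M_r(\La_p)$ has stable rank one, so $a+(ba'^*+\lambda(x,x'))z$ is invertible for some $z$. Put $t=t^+(-z^*x',c)$ for any Seifert matrix $c$. By \eqref{eq:t}, the coefficients of $E$ and $F$ in $tE'$ are $a-bc+\lambda(x,x')z$ and $b$, and these form a right invertible matrix. So $\lambda(-,E')$ maps the span of $\phi_1=t^{-1}\phi_0$ onto $\La_p^r$.

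We claim that, modulo $J$, the kernel of this map has a Lagrangian complement. For a pair $S,S^\vee$ this says that two subspaces of equal dimension have a common complement. In the other cases we have an $m$-dimensional subspace $Z$ of a $2m$-dimensional hyperbolic space over a finite field $k$, with basis $e_i,f_i$. If $m=1$, one of the coordinate lines is a complement. If $m\ge2$, the two coordinate Lagrangians and $e_1+f_2$ provide $2|k|^m$ isotropic vectors, so one of them, say $v$, lies outside $Z\cup Z^\perp$. The claim follows by induction, applied to the image of $Z\cap v^\perp$ in $v^\perp/\langle v\rangle$.

Lifting, we find a frame $\phi_1u=(E_2,F_2)$ with $\lambda(E',F_2)$ invertible, and \eqref{eq:chain} gives the first statement. If $\ol x=\ol x{}'=0$, then all the frames used have image in $\ol H{}^r$, which gives the second.
\end{proof}

The next lemma is in the spirit of Sharpe's normal form \cite{Sh}.

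\begin{lemma}\label{lem:seifert}
Let $g\in\cE(\phi_0)$ satisfy $g\phi_0=\phi_0H(a)$. Then $g|_L=s_{x,\Psi}$ for an invertible Seifert matrix $\Psi$ of even size with $[\Psi]=[a]\in K_1(\La_p)$.
\end{lemma}

\begin{proof}
Write $g=t_n\circ\dots\circ t_1$ with $n$ even, where $t_j=t^-(x_j,c_j)$ for odd $j$ and $t_j=t^+(x_j,c_j)$ for even $j$. Let $z_0=0$, let $z_1$ be a row vector and let $v\in L$. By \eqref{eq:t},
\[g(z_1E+v)=z_{n+1}E+z_nF+v+\sum_{j=1}^nz_jx_j,\qquad z_{j+1}=z_{j-1}-z_jc_j-\lambda\Bigl(v+\sum_{i<j}z_ix_i,\,x_j\Bigr).\]
Let $x$ be the concatenation of the $x_j$, and $z=(z_1,\dots,z_n)$. Take the upper triangular block matrix with diagonal blocks $c_j$ and blocks $\lambda(x_i,x_j)$ for $i<j$. Add $1$ in each position $(j+1,j)$ and $-1$ in each position $(j,j+1)$. The result is a Seifert matrix $\Psi$ for $x$, and the recursion reads
\[z\Psi+\lambda(v,x)=(0,\dots,0,-z_{n+1}).\]

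For $v=0$ we have $z_{n+1}=z_1a$. So elementary row operations turn the first block row of $\Psi$ into $(0,\dots,0,-a)$. Moving this row to the bottom, past an odd number of block rows, gives a triangular matrix with diagonal $1,\dots,1,-a$. The signs cancel, so $\Psi$ is invertible and $[\Psi]=[a]$.

For $z_1=0$ we have $z_{n+1}=0$, since $g$ preserves $L$. Hence $z=-\lambda(v,x)\Psi^{-1}$ and $g(v)=s_{x,\Psi}(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Transitivity follows from Lemma~\ref{lem:witt}, using Lemma~\ref{lem:special} in the marked case. If $\Psi$ has even size then $w_\Psi=H(\Psi)$ in $KU_1(\La_p)$. So Lemmas~\ref{lem:refl} and~\ref{lem:seifert} show that $T$ and $T^+$ are the kernels of the maps from $K_1(\La_p)$ to $\cF(L)$ and $\cF^+(L)$.

The Lagrangians of a hyperbolic quadratic space fall into two families. For orthogonal $S$, let $\delta_S\colon U_r(\La_p)\to\Z/2$ be the Dickson invariant at $S$, which records whether the families are exchanged. These invariants vanish on each $H(a)$. They can be prescribed arbitrarily on $U_1(\La_p)$, by lifting from $\La_p/J$.

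If $S\in\Sigma$, then every frame projects at $S$ to a frame of the hyperbolic space, and adjacent frames have their $E$ in the same family. So $\delta_S$ is defined on $\cF(L)$. A marked frame $(\phi,h)$ determines an isometry of $\ol V$ which extends $h$ and sends $\ol\phi_0$ to $\ol\phi$. Its determinant is unchanged by transvections, so $\delta_{\F_p}$ is defined on $\cF^+(L)$. This gives the surjections $\delta$.

It remains to prove exactness in the middle. Let $\phi_0u=(E',F')$ have $\delta=0$. By \eqref{eq:chain}, it suffices to find a frame $(E,F+x-cE)$ whose second half pairs invertibly with $E'$. This is a question modulo $J$.

Two Lagrangians have a common Lagrangian complement unless the space is quadratic and they lie in different families. So we may take $x=0$ at $S$ unless $S$ is orthogonal and $\delta_S(u)\ne0$. In that case $S\notin\Sigma$, so $q_S(v)\neq0$ for some $v\in L_S$. Split off a hyperbolic plane $\langle e,f\rangle$ with $e\in\langle E\rangle$ and $f\in\langle E'\rangle$. In its complement the two Lagrangians lie in the same family. To a common Lagrangian complement there we adjoin $f+v-q_S(v)e$, which is isotropic and pairs non-trivially with both $e$ and $f$.

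In the marked case $x$ vanishes at $\F_p$. We may then multiply its lift by an idempotent of augmentation zero, so that $\ol x=0$ and the marking is unchanged.
\end{proof}

We record two ways of finding elements of $T^+$.

\begin{lemma}\label{lem:unit}
Let $x,y\in L$ have Seifert matrices $c,d\in\La_p$. If $1+\lambda(x,y)+cd$ is a unit, then its class lies in $T$. If in addition $\ol x=0$, its class lies in $T^+$.
\end{lemma}

\begin{proof}
It is the class of the Seifert matrix $\Psi=\left(\begin{smallmatrix}c&1+\lambda(x,y)\\-1&d\end{smallmatrix}\right)$ for $(x,y)$. If $\ol x=0$ then $\varepsilon(c)=0$. So the lower right entry of $\varepsilon(\Psi)^{-1}$ vanishes, and the associated isometry is trivial on $\ol L$.
\end{proof}

\begin{lemma}\label{lem:pquot}
Let $P$ be the largest $p$-group quotient of $\pi$. If $L_S$ has a hyperbolic plane for each non-trivial $S$, then $T^+$ contains the kernel of $K_1(\La_p)\to K_1(\Z_pP)$. If $L_S$ has a hyperbolic plane for every $S$, then $\cF(L)=0$.
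\end{lemma}

\begin{proof}
By Gaussian elimination, $K_1(\La_p)$ is generated by the units of the local rings $e\La_pe$, where $e$ runs through the primitive idempotents. A hyperbolic plane at the simple module belonging to $e$ lifts to isotropic vectors $x_0,y$ with $\lambda(x_0,y)=e$. Given a unit $e+t$ of $e\La_pe$, apply Lemma~\ref{lem:unit} to $tx_0$ and $y$. This shows that the unit lies in $T$, and in $T^+$ if $\varepsilon(e)=0$. The second statement follows.

Now let $f$ be a primitive idempotent with $\varepsilon(f)=1$. The quotient of $\La_p$ by the ideal generated by $1-f$ is $\Z_pP$, since it is the largest quotient whose only simple module is trivial. So the kernel of $f\La_pf\to\Z_pP$ consists of sums of elements $ab\in J$, with $a\in f\La_pe$, $b\in e\La_pf$ and $\varepsilon(e)=0$. A unit $1+\sum a_ib_i$ can be factored as a product of units $1+a_i'b_i$, and $[1+ab]=[1+ba]\in T^+$. Hence the surjection $(f\La_pf)^\times\to K_1(\La_p)/T^+$ factors through the abelianisation of $(\Z_pP)^\times$, which is $K_1(\Z_pP)$. This proves the first statement.
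\end{proof}

\section{Computing frames over \texorpdfstring{$\Z\pi$}{the integral group ring}}\label{sec:global}

We now prove the local-global principle, and deduce Theorems~\ref{thm:A} and~\ref{thm:B} at the end of the section. Let $L=L_M$ and $L_p=L\otimes\Z_p$. We speak of the \emph{marked case} when $M$ is as in Theorem~\ref{thm:A} and we consider marked frames. In the \emph{unmarked case}, $M$ is as in Theorem~\ref{thm:B}.

\begin{definition}\label{def:B}
Let $\cB_p=\cF(L_p)$ and $\cB_p^+=\cF^+(L_p)/KU_1(\Z_p)$. Let $\cB(M)$ and $\cB^+(M)$ be the quotients of $\bigoplus_{p\mid|\pi|}\cB_p$ and $\bigoplus_{p\mid|\pi|}\cB_p^+$ by the diagonal images of $\sigma$ and the $H(\pm g)$, $g\in\pi$.
\end{definition}

The group $KU_1(\Z_p)$ is generated by $H(\Z_p^\times)$ and the involution $\sigma$, and $\delta_{\F_p}(\sigma)\neq0$. So \eqref{eq:intro} follows from Theorem~\ref{thm:local}.

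\begin{thm}\label{thm:global}
In the marked and unmarked cases respectively, completion gives bijections
\[\cF^+(L)/KU_1(\Z)\to\bigoplus_{p\mid|\pi|}\cB_p^+,\qquad\cF(L)\to\bigoplus_{p\mid|\pi|}\cB_p,\]
and these sets are finite. In the marked case, every rank $r$ frame of $\ol L\perp\ol H{}^r$ with $r\ge3$ lifts to a frame of $L\perp H^r$.
\end{thm}

For a finite simple module $S$, put $d_S=\dim S$, $h^i(S)=\dim H^i(\pi;S)$ and $e(S)=h^0(S)-h^1(S)+h^2(S)$, with dimensions taken over $k_S$.

\begin{lemma}\label{lem:rank}
If $S\neq\F_2$, then $\lambda_S$ has rank at least $\chi(M)d_S-e(S)-e(S^\vee)$. For $S=\F_2$ the bound must be lowered by two. If $p\nmid|\pi|$, then $\cB_p^+=0$ in the marked case and $\cB_p=0$ in the unmarked case.
\end{lemma}

\begin{proof}
By duality, $H_2(M;S)$ and $H_2(M;S^\vee)$ are perfectly paired and have dimension
\[\chi(M)d_S-h^0(S)-h^0(S^\vee)+h^1(S)+h^1(S^\vee).\]
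By the Hopf sequence, the spherical classes have codimensions $h^2(S^\vee)$ and $h^2(S)$. They all come from $L$ unless $S=\F_2$, in which case a subspace of codimension at most one does. This gives the bound.

Let $p\nmid|\pi|$ and let $S$ be non-trivial. Then $\lambda_S$ has rank at least $\chi(M)d_S\ge2$. If $\chi(M)d_S=2$, then $H_1(M;\Z)$ has odd order and $d_S=1$, so $S$ is not orthogonal. Thus $L_S$ has a hyperbolic plane. In the unmarked case so does $L_{\F_p}$, because $Q_M$ has one and $\ol L_p$ is the even sublattice of $Q_M\otimes\Z_p$. Now apply Lemma~\ref{lem:pquot} and Theorem~\ref{thm:local}.
\end{proof}

Let $V=L\perp H^r$ with $r\ge3$. The involution on $\Q\pi$ is positive, so it preserves each simple factor, and its fixed field $k_i$ in the centre of the $i$th factor is totally real. Take the isometry group of the $i$th component of $V\otimes\Q$, and let $G_i$ be the simply connected cover of the derived group of its identity component. This is an absolutely almost simple $k_i$-group of rank at least three. At each real place it has the form $\Spin(a,b)$, $\SU(a,b)$ or $\Sp(a,b)$, according as the representation of $\pi$ is real, complex or quaternionic.

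Let $\bG=\prod_i\operatorname{Res}_{k_i/\Q}G_i$. In the marked case, let $\bG'$ be the product of the factors belonging to non-trivial representations. In the unmarked case, let $\bG'=\bG$. Fix a rank $r$ frame $\phi$ of $V$, and let $\bH$ be its stabiliser in $\bG'$. We write $\A$ for the finite adeles of $\Q$.

\begin{lemma}\label{lem:trans}
For each of $\bG$, $\bG'$ and $\bH$, the rational points are dense in the $\A$-points. Let $k$ be $\Q$ or $\Q_p$. Any two rank $r$ frames of $V\otimes k$, which in the marked case have the same image in $\ol V\otimes k$, differ by an element of $\bG'(k)$.
\end{lemma}

\begin{proof}
The equivariant Euler characteristic and signature of a free action are multiples of the regular representation \cite[\S13B]{Wall}. So, away from the trivial representation, $V_\phi\otimes\R$ is the diagonal form over $\R\pi$ with $b^+(M)+1$ positive and $b^-(M)+1$ negative entries. Hence, at each factor of $\bG'$, the form $V_\phi$ is indefinite at every real place. The hypotheses on $M$ also ensure that the quadratic spaces which occur have dimension at least three.

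Now $\bH$ is the product of the corresponding groups for $V_\phi$. It is therefore semisimple and simply connected, with no compact factor over $\R$. The first statement is then the strong approximation theorem \cite[Theorem 7.12]{PlR}.

By Witt's theorem, the elements of $\bG'$ carrying $\phi$ to another such frame form an $\bH$-torsor. It has a real point if the frame is real, because the complement is indefinite. As $\bH$ is semisimple and simply connected, $H^1(\Q_p,\bH)$ is trivial and $H^1(\Q,\bH)\to H^1(\R,\bH)$ is injective \cite[Theorems 6.4 and 6.6]{PlR}. Only the components belonging to $\bG'$ play a role here, so this proves the second statement.
\end{proof}

The rational transvections $t^\pm(x,c)$ based at $\phi$ lift uniquely to the unipotent radicals $\bN^\pm$ of two opposite parabolic subgroups of $\bG$. Let $\Delta\subseteq\bG(\Q)$ be generated by the lifts of the transvections over $\La$, and $\Delta_p\subseteq\bG(\Q_p)$ by the lifts of those over $\La_p$. The definition of $\Delta_p$ makes sense for any rank $r$ frame of $V\otimes\Z_p$.

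\begin{lemma}\label{lem:open}
Each $\Delta_p$ is open. The group $\Delta$ is arithmetic, and its closure in $\bG(\A)$ is the open subgroup $\Delta_\A=\prod_p\Delta_p$.
\end{lemma}

\begin{proof}
The group $\Delta_p$ contains open subgroups of $\bN^\pm(\Q_p)$. It is Zariski dense, since $\bN^\pm$ generate $\bG$. So the $\Delta_p$-conjugates of the Lie algebras of $\bN^\pm$ span that of $\bG$, and $\Delta_p$ is open by the implicit function theorem.

In an almost simple group of rank at least two over a number field, arithmetic subgroups of the unipotent radicals of two opposite proper parabolic subgroups generate an arithmetic group. This theorem is due to Tits, Vaserstein and Raghunathan; see \cite{Ra92,Ve}. Applied to each $G_i$, it shows that $\Delta$ is arithmetic. Its closure is then open by strong approximation. The closure lies in $\prod_p\Delta_p$, and it contains each $\Delta_p$ by strong approximation for $\bN^\pm$.
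\end{proof}

The congruence subgroup property can fail for the quaternionic factors. The next lemma shows that the stabiliser absorbs this failure.

\begin{lemma}\label{lem:csp}
We have $\bG(\Q)\cap\Delta_\A\subseteq\Delta\cdot\bH(\Q)$.
\end{lemma}

\begin{proof}
Let $\wh\bG$ be the completion of $\bG(\Q)$ for the topology defined by its arithmetic subgroups, and let $C$ be the kernel of $\wh\bG\to\bG(\A)$. The closure $\wh\Delta$ of $\Delta$ is compact and open, and meets $\bG(\Q)$ in $\Delta$. Moreover $\bG(\Q)\cap\Delta_\A\subseteq\wh\Delta C$. So it suffices to show that $C$ lies in the closure of $\bH(\Q)$. We may treat one factor $G=G_i$, defined over $k=k_i$, at a time.

Let $\mathcal V$ be a finite set of places containing the real ones. As $G$ has rank at least two, its $\mathcal V$-congruence kernel is central \cite{Ra76}. By \cite[Theorems 2 and 3]{PR}, its order therefore divides the number of roots of unity in $k$, which is two. Furthermore, it is trivial if $\mathcal V$ contains a finite place, or a real place $v$ at which $G(k_v)$ is not topologically simply connected. This disposes of the types $\Spin(a,b)$ and $\SU(a,b)$.

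Let $G$ be of type $\Sp(a,b)$ and let $G_0$ be the corresponding factor of $\bH$. Suppose that $C$ has order two and meets the closure of $G_0(k)$ trivially. By strong approximation, this closure maps isomorphically onto the finite adelic points of $G_0$. So the extension $\wh G$ splits over $G_0(k_v)$ for each finite place $v$.

Choose $v$ at which the simple factor of $\Q\pi$ splits. Then $G_0(k_v)\subseteq G(k_v)$ is a standard inclusion $\Sp_{2m}(k_v)\subseteq\Sp_{2n}(k_v)$ with $m\ge1$, so it contains the $SL_2$ of a long root. A topological central extension of $\Sp_{2n}(k_v)$ which splits over such an $SL_2$ is split \cite[Chapter III]{Mo}. Hence $G(k_v)$ lifts to a closed subgroup $Z\subseteq\wh G$. This is normal, being the commutator subgroup of the preimage of $G(k_v)$.

Choose a compact open subgroup $O\subseteq\wh G/Z$ with $O\cap C=1$, and let $\mathcal V$ consist of $v$ and the real places. Since $G(k)$ is dense in $\wh G/Z$, the group $G(k)\cap O$ has index two in the $\mathcal V$-congruence subgroup $G(k)\cap OC$, and has the same congruence closure. This contradicts the triviality of the $\mathcal V$-congruence kernel.
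\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
In the marked case we represent all classes by special frames, using Lemma~\ref{lem:special}.

\emph{Surjectivity.} Let $\phi_p$, for $p\mid|\pi|$, be local frames of a common rank $r\ge3$. By Lemma~\ref{lem:trans}, $\phi_p=g_p\phi_0$ with $g_p\in\bG'(\Q_p)$. Choose $\gamma\in\bG'(\Q)$ which is close to $g_p$ at these primes and preserves $V\otimes\Z_p$ at all others. Then $\gamma\phi_0$ is a frame of $V$. It is equivalent to each $\phi_p$ by Lemma~\ref{lem:open}. In the marked case the equivalence respects markings, as it is given by an element of $\bG'(\Q_p)$.

\emph{Injectivity.} Let $\phi$ and $\phi'$ have the same image. By Lemma~\ref{lem:rank} their local classes agree at every prime. Write $\phi'=\gamma\phi$ with $\gamma\in\bG'(\Q)$. Since $\Delta_\A$ is open, $\gamma\in\Delta_p$ for almost all $p$. So, after a single stabilisation, we may assume that the local equivalences hold in rank $r$ for all $p$.

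We claim that $\phi'=\eta_p\phi$ with $\eta_p\in\Delta_p\cap\bG'(\Q_p)$. This is immediate in the unmarked case. In the marked case we have $\phi'=g_p\phi u_p$, where $g_p\in\Delta_p$ is the identity on $\ol L_p$ and $u_p\in U_r(\Z_p)$. Then $g_p$ acts on $\ol V\otimes\Z_p$ as $1\oplus u_p^{-1}$, so $u_p$ has trivial determinant and spinor norm. It therefore has two lifts to $\Spin_{2r}(\Z_p)$. This group is generated by the lifts of the $t^\pm(0,c)$, and so maps into $\Delta_p$. For one of the two lifts, the product with $g_p$ lies in $\bG'(\Q_p)$. This proves the claim.

Put $\eta=(\eta_p)\in\Delta_\A$. Then $\eta^{-1}\gamma$ lies in $\bH(\A)$, which equals $(\bH(\A)\cap\Delta_\A)\bH(\Q)$ by Lemma~\ref{lem:trans}. We are free to multiply $\gamma$ on the right by $\bH(\Q)$. So we may assume that $\gamma\in\Delta_\A$, and then, by Lemma~\ref{lem:csp}, that $\gamma\in\Delta\cap\bG'(\Q)$. Hence $\phi'$ is equivalent to $\phi$, and in the marked case the markings correspond.

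\emph{Finiteness.} The units of $\La_p$ surject onto $K_1(\La_p)$. So, by the proof of Theorem~\ref{thm:local}, the compact group $U_1(\La_p)$ surjects onto $\cB_p$. Likewise the kernel of $U_1(\La_p)\to U_1(\Z_p)$ surjects onto $\cB_p^+$. By Lemmas~\ref{lem:trans} and~\ref{lem:open}, the elements of these groups which are close to the identity fix the class of $\phi_0$. Hence the images are finite.

\emph{Lifting.} Let $\rho$ be a rank $r$ frame of $\ol V$. It lifts to a frame $\phi_p$ of $V\otimes\Z_p$, by Lemma~\ref{lem:witt} for the trivial group and the fact that transvections lift. Let $\phi_\Q$ be the frame of $V\otimes\Q$ which equals $\rho$ at the trivial representation and $\phi_0$ at the others. It is integral at almost all $p$. At the remaining primes write $\phi_p=g_p\phi_\Q$ with $g_p\in\bG'(\Q_p)$, and approximate as in the proof of surjectivity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
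By Theorem~\ref{thm:global}, the group $\cB^+(M)$ is the set of marked frames modulo stabilisation and moves. Given $(W,h)$, write $W=W(\phi_0,\phi)$ and let $\beta(W,h)$ be the class of $(\phi,h)$. Theorem~\ref{thm:top} and \eqref{eq:stack} show that this is well defined and satisfies (i). Part (ii) holds because every frame defines a bordism.

For additivity, note that $(\phi,h)$ gives isometries $L_{M'}\perp H^r\cong L_M\perp H^r$ and $\ol L_M\cong\ol L_{M'}$. These induce a bijection $\cF^+(L_{M'})\to\cF^+(L_M)$, and similarly at each prime. The local bijections commute with the right action of the abelian group $KU_1(\La_p)$. So $\cB^+(M')$ and $\cB^+(M)$ are the same quotient of $\bigoplus_pKU_1(\La_p)$, and the induced map between them is translation by $\beta(W,h)$. By \eqref{eq:stack}, this map corresponds to composition with $(W,h)$.

For (iii), let $A$ be the given lattice. By \cite[Corollary 1.9.4 and Theorem 1.14.2]{Ni}, the isomorphism of discriminant forms is induced by an isometry $\ol L_M\perp\ol H{}^3\cong A\perp\ol H{}^3$. This gives a frame of $\ol L_M\perp\ol H{}^3$ with complement $A$. Lift it to a frame $\phi$ by Theorem~\ref{thm:global}, and take $W=W(\phi_0,\phi)$.

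In the unmarked case the same arguments give an additive, surjective invariant $\beta(W)\in\cB(M)$ which detects $s$-cobordisms. For $X\in\Omega_5(\xi)$ put $\beta(X)=\beta((M\times I)\sqcup X)$. Two normal bordisms with the same ends differ by such an $X$, so we obtain a surjection $\cS(M)\to\coker\beta$. If $M'$ and $M''$ have the same image, we can choose bordisms to them with $\beta(W')=\beta(W'')$. Then $-W'\cup W''$ is represented by an $s$-cobordism, and so $M'=M''$ in $\cS(M)$.
\end{proof}

\section{Computing \texorpdfstring{$\cB^+(M)$ and $\cB(M)$}{the obstruction groups}}\label{sec:vanish}

We will deduce Theorem~\ref{thm:C} from the following vanishing result, and then give examples in which the groups are non-zero.

\begin{prop}\label{prop:vanish}
We have $\cB^+(M)=0$ in each of the following cases.
\begin{enumerate}[\normalfont(i)]
\item The group $\pi$ has a presentation with $m$ generators and $n$ relators, and $b_2(M)\ge2(n-m)+3$.
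\item The group $\pi$ has periodic cohomology, and $b_2(M)\ge1$.
\end{enumerate}
\end{prop}

Let $P$ be the largest $p$-group quotient of $\pi$. Write $I$ for the augmentation ideal of $\Z_pP$, and $\fm=(p,I)$ for its maximal ideal. Note that $\fm I=I\fm$.

\begin{lemma}\label{lem:approx}
Let $b_2(M)\ge1$, and suppose that $\lambda_S$ has rank at least three for each non-trivial simple $\F_p\pi$-module $S$. Then $\cB_p^+=0$ under either of the following conditions.
\begin{enumerate}[\normalfont(a)]
\item The pairing $\lambda_{\F_p}$ is non-zero.
\item The images of the elements $\lambda(x,y)$ with $\ol x=\ol y=0$ generate $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pquot}, $\cB_p^+$ is a quotient of $1+I$. The kernel is open, by the proof of finiteness in Theorem~\ref{thm:global}. So it suffices to show that it is dense.

In both cases $I/\fm I$ is spanned by values $\lambda(x,y)$ such that $\ol x=0$ and the Seifert matrices $c,d$ of $x,y$ satisfy $cd\in\fm I$. In case (b) this is clear, as $c,d\in I$. In case (a), choose $x_0,y$ such that $\lambda(x_0,y)$ is a unit of $\Z_pP$, and take $x=(g-1)x_0$. Then we may take $c\in I^2$.

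Let $z\in\fm^j$, with $z\in\Z_p$ if $j=0$. Apply Lemma~\ref{lem:unit} to $zx$ and $y$, lifting $z$ to $f\La_pf$ for a primitive idempotent $f$ of augmentation one. The resulting element of $\La_p$ is congruent to $1$ modulo $J$, and so is a unit. Hence the kernel contains
\[1+z\lambda(x,y)+zcz^*d\equiv1+z\lambda(x,y)\mod\fm^{j+1}I.\]
These elements generate $(1+\fm^jI)/(1+\fm^{j+1}I)$ for every $j$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
In case (i), the presentation complex shows that $e(S)\le(1-m+n)d_S$. By Lemma~\ref{lem:rank}, $\lambda_S$ has rank at least three for $S\ne\F_2$, and $\lambda_{\F_2}\ne0$. So Lemma~\ref{lem:approx}(a) applies at every prime.

In case (ii), all Sylow subgroups are cyclic or quaternion, and every subgroup of $\pi$ has trivial Schur multiplier. Let $S$ be a non-trivial simple $\F_p\pi$-module. We claim that $e(S)+e(S^\vee)\le2d_S-2$.

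If the Sylow $p$-subgroup is quaternion, then the $p$-period is four \cite{Sw60}. Tate duality gives $h^2(S)=h^1(S^\vee)$, so the sum is zero. If the Sylow subgroup is cyclic and acts non-trivially on $S$, then restriction to it shows that $h^2(S)$ and $h^2(S^\vee)$ are less than $d_S$. If it is cyclic and acts trivially, then the kernel $\pi_0$ of the action has index prime to $p$. As $H_2(\pi_0;\Z)=0$ and the $p$-part of $H_1(\pi_0;\Z)$ is cyclic, $H^1(\pi_0;\F_p)\cong H^2(\pi_0;\F_p)$ as $\pi$-modules. So $e(S)=e(S^\vee)=0$. This proves the claim, and $\lambda_S$ has rank at least three by Lemma~\ref{lem:rank}.

Since $\pi_2(M)\to Q_M$ is onto, condition (a) holds for odd $p$. For $p=2$ we check (b). We have $I/\fm I=H_1(\pi;\F_2)$. So, for each surjection $\pi\to\Z/2=\langle t\rangle$, we need $x,y$ with $\ol x=\ol y=0$ such that $\lambda(x,y)$ maps to an odd multiple of $1-t$. This means that $x\cdot y$ is odd in the corresponding double cover $\wh M$.

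The map $\pi_2(M)\to Q_{\wh M}$ is onto. The kernel of $Q_{\wh M}\to Q_M$ is a primitive sublattice of rank $b_2(M)+2$ in a unimodular lattice of rank $2b_2(M)+2$. It is therefore not totally isotropic modulo two, which gives the required $x$ and $y$. They lie in $L$, since their images in $Q_M$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $h\colon Q_M\to Q_{M'}$ be an isometry. By Theorem~\ref{thm:A} and Proposition~\ref{prop:vanish}, it suffices to find a normal bordism compatible with $h$. In both cases $H_2(\pi;\Z)=0$, so $\ol L_M$ is the even sublattice of $Q_M$. If $Q_M$ is even then $D_M=0$, and any normal bordism will do.

If $Q_M$ is odd then $D_M$ has order four. The isomorphisms induced by $h$ and by a stable homeomorphism agree on the subgroup $Q_M/\ol L_M$. So they differ at most by the exchange of the two other elements, which are represented by halves of characteristic vectors. The universal cover of $M$ is not spin, and so
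\[M\#(S^2\times S^2)\cong M\#\mathbb{CP}^2\#\ol{\mathbb{CP}}{}^2.\]
Complex conjugation on $\mathbb{CP}^2$ gives a homeomorphism which induces the reflection in a vector $v$ of square one. For a characteristic vector $c$, it sends $c/2$ to $c/2-(c\cdot v)v$. As $c\cdot v$ is odd, this is the exchange in question. Composing with it if necessary, we obtain a stable homeomorphism, and hence a normal bordism, compatible with $h$.
\end{proof}

\begin{example}
Let $\pi=(\Z/m)^d$, where $d\ge3$ and $m$ is odd with $t\ge1$ distinct prime factors. Let $M$ be the double of the standard presentation complex $X$, as in \cite{KS,HN}. It is spin, with signature zero and $b_2(M)=d(d-1)$. For $p\mid m$, the form $L_p$ is hyperbolic on $\pi_2(X)\otimes\Z_p$. Its values generate the same ideal as the entries of the third differential in the standard resolution, namely the ideal generated by $m$ and the augmentation ideal. Non-trivial simple modules have no cohomology, so $\Sigma=\{\F_p\}$ by Lemma~\ref{lem:rank}.

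By Lemmas~\ref{lem:unit} and~\ref{lem:pquot}, $T_p$ contains the units congruent to $1$ modulo this ideal. Modulo the ideal, Seifert matrices are skew, so their determinants are exactly the squares. Hence $\cB_p$ has order four, and there is an exact sequence
\[0\to(\Z/m)^\times/\pm(\Z/m)^{\times2}\to\cB(M)\to(\Z/2)^{t-1}\to0.\]
The group $\Omega_5(\xi)=\Omega_5^{\mathrm{TopSpin}}(B\pi)$ has odd order, so Theorem~\ref{thm:B} gives $\cS(M)\cong\cB(M)$. The group on the left is the one which appears for the quadratic bias in \cite{HN}, before automorphisms of $\pi$ are divided out. The full set $\cS(M)$ is larger by a factor of $2^{t-1}$.
\end{example}

\begin{example}
Let $\pi=(\Z/5)^3\rtimes\Z/4$, where the generator acts as multiplication by $2$. Let $S$ be the sign module over $\F_5$. Then $h^0(S)=h^1(S)=0$ and $h^2(S)=3$, while $e(S')\le d_{S'}$ for every other finite simple module $S'$. By \cite{Sw65} and \cite[Theorem 3.8]{AH}, there is a 4-manifold $M$ with fundamental group $\pi$ and $\chi(M)=6$ which is stably a double. The image of $H^2(\pi;S)$ is a Lagrangian in the six-dimensional space $H^2(M;S)$, and the spherical classes form its annihilator. Hence $q_S=0$, and $\cB^+(M)\ne0$ by \eqref{eq:intro}.
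\end{example}

\begin{thebibliography}{KNR22}

\bibitem[AH23]{AH} A.~Adem and I.~Hambleton, \emph{Minimal Euler characteristics for even-dimensional manifolds with finite fundamental group}, Forum Math. Sigma \textbf{11} (2023); arXiv:2103.00703.

\bibitem[Bas73]{Bass} H.~Bass, \emph{Unitary algebraic $K$-theory}, Lecture Notes in Math. 343, Springer, 1973, 57--265.

\bibitem[Bau88]{Bau} S.~Bauer, \emph{The homotopy type of a 4-manifold with finite fundamental group}, Lecture Notes in Math. 1361, Springer, 1988, 1--6.

\bibitem[Bro79]{Br} W.~J.~Browning, \emph{Homotopy types of certain finite CW-complexes with finite fundamental group}, Ph.D. thesis, Cornell University, 1979.

\bibitem[CS11]{CS} D.~Crowley and J.~Sixt, \emph{Stably diffeomorphic manifolds and $l_{2q+1}(\Z[\pi])$}, Forum Math. \textbf{23} (2011), 483--538.

\bibitem[FQ90]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

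\bibitem[HK88]{HK88} I.~Hambleton and M.~Kreck, \emph{On the classification of topological 4-manifolds with finite fundamental group}, Math. Ann. \textbf{280} (1988), 85--104.

\bibitem[HK93]{HK93} I.~Hambleton and M.~Kreck, \emph{Cancellation of hyperbolic forms and topological four-manifolds}, J. Reine Angew. Math. \textbf{443} (1993), 21--47.

\bibitem[HN24]{HN} I.~Hambleton and J.~Nicholson, \emph{Four-manifolds, two-complexes and the quadratic bias invariant}, arXiv:2412.15089.

\bibitem[KNR22]{KNR} D.~Kasprowski, J.~Nicholson and B.~Ruppik, \emph{Homotopy classification of 4-manifolds whose fundamental group is dihedral}, Algebr. Geom. Topol. \textbf{22} (2022), 2915--2949.

\bibitem[KPR20]{KPR} D.~Kasprowski, M.~Powell and B.~Ruppik, \emph{Homotopy classification of 4-manifolds with finite abelian 2-generator fundamental groups}, arXiv:2005.00274.

\bibitem[Knu91]{Kn} M.-A.~Knus, \emph{Quadratic and Hermitian forms over rings}, Springer, 1991.

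\bibitem[Kre99]{Kr} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[KS84]{KS} M.~Kreck and J.~A.~Schafer, \emph{Classification and stable classification of manifolds: some examples}, Comment. Math. Helv. \textbf{59} (1984), 12--38.

\bibitem[Moo68]{Mo} C.~C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES \textbf{35} (1968), 5--70.

\bibitem[Nik80]{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. \textbf{14} (1980), 103--167.

\bibitem[PlR94]{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PRT20]{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[PrR08]{PR} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

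\bibitem[Qui79]{Qu} F.~Quinn, \emph{Open book decompositions, and the bordism of automorphisms}, Topology \textbf{18} (1979), 55--73.

\bibitem[Rag76]{Ra76} M.~S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES \textbf{46} (1976), 107--161.

\bibitem[Rag92]{Ra92} M.~S.~Raghunathan, \emph{A note on generators for arithmetic subgroups of algebraic groups}, Pacific J. Math. \textbf{152} (1992), 365--373.

\bibitem[Sha72]{Sh} R.~W.~Sharpe, \emph{On the structure of the unitary Steinberg group}, Ann. of Math. \textbf{96} (1972), 444--479.

\bibitem[Swa60]{Sw60} R.~G.~Swan, \emph{The $p$-period of a finite group}, Illinois J. Math. \textbf{4} (1960), 341--346.

\bibitem[Swa65]{Sw65} R.~G.~Swan, \emph{Minimal resolutions for finite groups}, Topology \textbf{4} (1965), 193--208.

\bibitem[Ven22]{Ve} T.~N.~Venkataramana, \emph{Unipotent generators for arithmetic groups}, arXiv:2201.00306.

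\bibitem[Wal73]{Wall73} C.~T.~C.~Wall, \emph{On the classification of Hermitian forms. III. Complete semilocal rings}, Invent. Math. \textbf{19} (1973), 59--71.

\bibitem[Wal99]{Wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
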